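\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\tr}{tr}

\title[Moduli spaces of positive curvature on $S^4$]{Non-contractibility of the moduli spaces of metrics with positive Ricci or scalar curvature on the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

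\begin{document}

\begin{abstract}
We prove that the moduli spaces of metrics with positive Ricci curvature and with positive scalar curvature on $S^4$ have homotopy and homology groups of infinite rank in infinitely many degrees. This remains true if the curvature operator is also required to be almost nonnegative.
\end{abstract}

\maketitle

\section{Introduction}

Once a closed manifold $M$ is known to carry metrics satisfying a curvature inequality, the next problem is to describe all of them. One asks for the topology of the space of such metrics, and of its quotient by $\Diff(M)$, the moduli space. Spaces of metrics always have the $C^\infty$-topology, and $\cR_+(M)$ denotes the space of metrics with positive scalar curvature.

In dimension three the answers are simple. Hamilton's theorem \cite{Ham1} retracts the moduli space of metrics with positive Ricci curvature on $S^3$ onto the round metrics. Marques \cite{Mar} proved that $\cR_+(S^3)$ is path-connected, and Bamler and Kleiner \cite{BK} proved that it is contractible. In high dimensions the moduli spaces can be disconnected and can have nontrivial higher homotopy groups; see \cite{KS}, \cite{BHSW}.

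In dimension four, Ricci flow gives similar results under stronger assumptions. It retracts the moduli space of metrics with positive curvature operator on $S^4$ onto the round metrics \cite{Ham2}. Using the surgery theory of \cite{Ham3}, \cite{CTZ}, Chen and Huang \cite{CH} proved that the moduli space of metrics with positive isotropic curvature on $S^4$ is path-connected. They also drew attention to the space $\cR_+(S^4)/\Diff(S^4)$.

Two spaces related to this one are known to be complicated. Kang, Park and Taniguchi \cite{KPT} recently showed that $\cR_+(S^4)$ is disconnected and has infinitely many nonzero homotopy groups. The metrics they separate differ by a diffeomorphism. Botvinnik and Watanabe \cite{BW} found rational homotopy in the moduli space of positive scalar curvature metrics on $D^4$ relative to the boundary, where the diffeomorphism group acts freely. As far as we know, it has remained undecided whether the moduli space of $S^4$ itself is contractible, for positive scalar curvature or for positive Ricci curvature.

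We show that both spaces are far from contractible. Let $\Rm_g$ be the curvature operator and $R_g$ the scalar curvature of $g$. For $\varepsilon>0$ put
\[
\cR_\varepsilon=\{g \text{ on } S^4:\ \Ric_g>0,\ \ \Rm_g>-\varepsilon R_g\,\mathrm{Id}\}.
\]
The isotropic curvatures of such a metric exceed $-4\varepsilon R_g$. We write $\Diff_+$ for the group of orientation-preserving diffeomorphisms.

\begin{thm}\label{t1.1}
Let $\cR$ be a $\Diff(S^4)$-invariant set of metrics on $S^4$ which contains $\cR_\varepsilon$ for some $\varepsilon>0$. For example, $\cR$ may consist of all metrics with positive Ricci curvature, or of all metrics with positive scalar curvature. Then, for a suitable base point, the groups $\pi_k$ and $H_k$ have infinite rank
\begin{enumerate}
\item for $\cR/\Diff(S^4)$, when $k=5,9,13,\dots$;
\item for $\cR/\Diff_+(S^4)$, when $k\geq3$ is odd.
\end{enumerate}
\end{thm}

The theorem does not decide whether these moduli spaces are connected. It does show that the retractions mentioned above have no analogue for $\cR_\varepsilon$, however small $\varepsilon$ is. In fact the spheres we construct cannot be contracted even in the moduli space of all metrics on $S^4$.

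The topology comes from metrics with circle symmetry. Transverse to the locus of such metrics, the oriented moduli space looks rationally like a cone over $\mathbb{CP}^\infty$, as a moduli space of connections does near a reducible. If the circle lies in no larger compact connected group, this cone defines cohomology classes of odd degree. Linear circle actions on $S^4$ lie in a torus, and by Grove and Wilking \cite{GW} they are the only ones that preserve a metric of nonnegative sectional curvature. Non-linear actions were found by Fintushel \cite{Fin} and Pao \cite{Pao}. We show that infinitely many of them preserve metrics in $\cR_\varepsilon$.

\begin{thm}\label{t1.2}
There are pairwise non-conjugate, non-linear smooth circle actions $\alpha_n$ on $S^4$, $n=3,5,7,\dots$, each of which preserves a metric in $\cR_\varepsilon$ for every $\varepsilon>0$. The subgroup $\Z_n$ of $\alpha_n$ has a knotted two-sphere as its fixed set.
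\end{thm}

We obtain $S^4$ by surgery on a circle in a mapping torus of the lens space $L(3,1)$. The main geometric step is to do this surgery inside $\cR_\varepsilon$, for an arbitrary compact family of framings and compatibly with rotation of the circle. Framings that rotate at constant speed give the actions $\alpha_n$. Products of such framings, as in Bott and Samelson \cite{BS}, give cycles on which our cohomology classes are nonzero.

Surgery with positive Ricci curvature goes back to Sha and Yang \cite{SY} and Wraith \cite{Wr}. To allow arbitrary framings of a circle we need the linking two-sphere to be very small. We achieve this by first giving $L(3,1)$ an arbitrarily sharp conical point, adapting ideas of Perelman \cite{Per} and of Colding and Naber \cite{CN}.

Section \ref{s2} contains preliminaries. We construct the metrics on the lens space in Section \ref{s3} and perform the surgery in Section \ref{s4}. Theorem \ref{t1.2} is proved in Section \ref{s5}. The cohomology classes are defined in Section \ref{s6}, and Theorem \ref{t1.1} is proved in Section \ref{s7}.

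\section{Preliminaries and a gluing lemma}\label{s2}

The number $\varepsilon>0$ is fixed throughout the paper.

\subsection{Admissible metrics}

We call a three-dimensional curvature tensor \emph{admissible} if $\Ric>0$ and all sectional curvatures exceed $-\varepsilon R$. These tensors form an open convex cone. A metric is admissible if its curvature is admissible everywhere.

For a metric $dt^2+g_t$, where the $g_t$ are metrics on a surface, the shape operator of the slices is $S=\frac12g_t^{-1}g_t'$. The curvature tensor has three parts: the radial curvature $-S'-S^2$, the Codazzi terms $d^\nabla S$, and the tangential curvature $K_{g_t}-\det S$.

The next lemma is a version of Perelman's gluing lemma \cite{Per}.

\begin{lem}\label{l2.1}
Let two admissible three-manifolds be glued by an isometry of compact boundary components. Write the metric as $dt^2+g_t^-$ for $t\leq0$ and as $dt^2+g_t^+$ for $t\geq0$. Suppose that $\partial_tg^-_t-\partial_tg^+_t$ is positive definite at $t=0$. Then for every sufficiently small $t_0>0$ the metric can be changed on $|t|<t_0$ to a smooth admissible metric. The change respects all isometries that preserve both pieces.
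\end{lem}

\begin{proof}
Extend $g_t^\pm$ smoothly across $t=0$ by a fixed linear extension operator in $t$. Put $D_t=(g^-_t-g^+_t)/t$, so that $D_0>0$. Fix a smooth function $\psi_1$ with $\psi_1(t)=t$ for $t\leq-1$, $\psi_1(t)=0$ for $t\geq1$, and $\psi_1''<0$ on $(-1,1)$. Let $\psi(t)=t_0\psi_1(t/t_0)$ and
\[
g_t=g_t^++\psi(t)D_t .
\]
On $|t|\leq t_0$ we have $\psi=O(t_0)$ and $0\leq\psi'\leq1$. Hence the curvature tensor of $dt^2+g_t$ has the form
\[
|\psi''|\,\big(T+O(t_0)\big)+\big(A(\psi')+O(t_0)\big).
\]
Here $T$ has radial part $D_0/2$ and no other components, so it is admissible. The tensor $A(\mu)$ is continuous in $\mu\in[0,1]$ and independent of $t_0$. The tensors $A(0)$ and $A(1)$ are the curvatures of the two pieces at $t=0$, so $A(\mu)$ is admissible for $\mu$ near $0$ or $1$. Where $\psi'$ takes such values, the sum is admissible by convexity. Elsewhere $|\psi''|\geq c/t_0$ with $c>0$, and the first term dominates.
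\end{proof}

\subsection{Moduli spaces}

Let $\Met$ be the space of all metrics on $S^4$, and let $\cD$ be $\Diff(S^4)$ or $\Diff_+(S^4)$. The space $\cM=\Met/\cD$ is metrizable \cite{Bou}. Write $\Isom(g)$ for the stabilizer of $g$ in $\cD$. By Ebin's slice theorem \cite{Ebin}, the orbit of $g$ has arbitrarily small invariant neighborhoods $\cD\times_{\Isom(g)}\mathcal V$, where the slice $\mathcal V$ contracts equivariantly to $g$. In particular $\Isom(g')\subset\Isom(g)$ for $g'\in\mathcal V$.

For an invariant set $\cU\subset\Met$, let $\cU_{\cD}=E\cD\times_{\cD}\cU$ be the Borel construction. If $\cU$ is open and all its stabilizers are finite, then
\begin{equation}\label{2.1}
H^*(\cU/\cD;\Q)\longrightarrow H^*(\cU_{\cD};\Q)\quad\text{is an isomorphism.}
\end{equation}
Indeed, the slices give a basis of contractible open sets in $\cU/\cD$ whose preimages are classifying spaces of finite groups, and the Leray spectral sequence applies. The same holds for a circle action on a manifold without fixed points.

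\section{Metrics on a punctured lens space}\label{s3}

Write the points of $S^3\subset\mathbb C^2$ as $(\cos t\,e^{ix},\sin t\,e^{iy})$ with $0\leq t\leq\pi/2$. Let $L=L(3,1)$ be the quotient by the cube roots of unity, and let $\sigma$ be the involution of $L$ induced by complex conjugation. The ball $\{\cos t\cos x\geq1/\sqrt2\}$ has radius $\pi/4$ in the round metric. It therefore projects to an embedded $\sigma$-invariant ball $B\subset L$, centered at a fixed point $p$ of $\sigma$. Put $L_0=L\setminus\operatorname{int}B$.

\subsection{The outer part}

For $\tau>0$ let $b(u)=u(1+u^2/\tau^2)^{-1/8}$, and consider
\[
\gamma_\tau=dt^2+\cos^2t\,dx^2+b(\sin t)^2dy^2 .
\]
As $b$ is odd and $b'(0)=1$, this is a smooth metric on $S^3$. It descends to a $\sigma$-invariant metric on $L$.

\begin{lem}\label{l3.1}
The metric $\gamma_\tau$ has positive sectional curvature. The principal curvatures of $\partial B$, for the normal pointing out of $B$, are at most $1$. The induced metric on $\partial B$ is rotationally symmetric, has Gauss curvature at least $3/2$, and has area tending to zero as $\tau\to0$.
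\end{lem}

\begin{proof}
For $u\geq0$, direct computation gives
\[
\tfrac34\leq ub'/b\leq1,\qquad b''\leq0,\qquad b\leq\tau^{1/4}u^{3/4}.
\]
Put $u=\sin t$. The curvature operator is diagonal in the coordinate frame, with eigenvalues $1$, $ub'/b$ and $(ub'-b''\cos^2t)/b$. These are positive.

The metric $\gamma_\tau$ is a warped product over the unit hemisphere $dt^2+\cos^2t\,dx^2$. The sphere $\partial B$ lies over half of a circle of radius $\pi/4$, which has geodesic curvature $1$. Along this half circle the normal derivative of $u$ is $u$. So the principal curvatures are $1$ and $ub'/b$.

In terms of arclength $\ell$ on the half circle, $u=\sin(\sqrt2\,\ell)/\sqrt2$. The induced metric is $d\ell^2+b(u)^2dy^2$, with curvature
\[
(2ub'-u_\ell^2\,b'')/b\geq 3/2 .
\]
The statement about the area follows from the bound on $b$.
\end{proof}

\subsection{The neck}

If a boundary component is a round sphere and is totally umbilic, we define its \emph{slope} to be its radius times its principal curvature for the inward normal. This number is scale invariant. For the truncated cone $d\rho^2+s^2\rho^2g_{S^2}$, $\rho\geq1$, it equals $s$.

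\begin{prop}\label{p3.2}
For every $s_0>0$ there is a $\sigma$-invariant admissible metric on $L_0$ whose boundary is round and totally umbilic, with slope less than $s_0$.
\end{prop}

\begin{proof}
Let $g_1$ be the metric induced by $\gamma_\tau$ on $\partial B$, and write its area as $4\pi m^2$. Choose $\tau$ so small that $2m<s_0$. In the area coordinate $z\in[-m^2,m^2]$,
\[
g_1=q_1(z)^{-1}dz^2+q_1(z)\,dy^2,\qquad K_{g_1}=-q_1''/2 .
\]
The function $q_1$ is smooth and even, with $q_1(\pm m^2)=0$ and $q_1'(\pm m^2)=\mp2$. The involution is $\sigma(z,y)=(-z,-y)$.

The function $q_0=(m^4-z^2)/m^2$ has the same properties. It defines a round metric $g_0$ of radius $m$, whose curvature is at least $3/2$ by the Gauss--Bonnet theorem. Convex combinations of $q_0$ and $q_1$ give a smooth path $g_s$, $s\in[0,1]$, of $\sigma$-invariant metrics on $S^2$. They all have $K\geq3/2$ and area form $dz\,dy$. We parametrize the path to be constant near both ends. The endomorphism $P=g_s^{-1}\partial_sg_s$ is trace-free.

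Let $c=11/10$. For small $\eta>0$ put $\kappa=\eta^{3/2}$ and consider
\[
d\rho^2+a(\rho)^2g_{1+\eta\log\rho},\qquad a(\rho)=c\rho^{1-\kappa},\qquad e^{-1/\eta}\leq\rho\leq1 .
\]
On this interval $a/\rho$ and $a'$ both equal $c+O(\sqrt\eta)$. Here and below the constants depend only on the path $g_s$. The shape operator is
\[
S=\frac{1-\kappa}{\rho}\,I+\frac{\eta}{2\rho}\,P .
\]
So the radial curvature and the Codazzi terms are $O(\eta)\rho^{-2}$, and the tangential curvature is $\big(K/c^2-1+O(\sqrt\eta)\big)\rho^{-2}$. Since $K/c^2-1>1/5$, all sectional curvatures exceed $-\varepsilon R$ when $\eta$ is small.

Because $\tr P=0$,
\[
\rho^2\Ric(\partial_\rho,\partial_\rho)=2\kappa(1-\kappa)-\tfrac14\eta^2\tr P^2\geq\eta^{3/2}.
\]
The mixed components of $\rho^2\Ric$ are $O(\eta)$, and its tangential block is at least $1/10$. As $\eta^2=o(\eta^{3/2})$, the Ricci tensor is positive definite for small $\eta$. Thus the neck is admissible.

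The inner end is round and umbilic, with slope $ma'<2m<s_0$. Multiply the neck metric by $c^{-2}$. The outer end then has metric $g_1$ and principal curvatures $c(1-\kappa)>1$. By Lemmas \ref{l3.1} and \ref{l2.1} we can glue it equivariantly to $(L_0,\gamma_\tau)$. This only adds a collar to $L_0$.
\end{proof}

\section{Surgery}\label{s4}

\subsection{The manifolds $M_\lambda$}

For $v\in S^2$, let $O_v(\vartheta)\in SO(3)$ be the rotation about $v$ through the angle $\vartheta$. Identify $\partial L_0$ with $S^2$ so that $\sigma$ acts as $O_e(\pi)$ for a fixed $e\in S^2$. Attach the collar $(0,3]\times S^2$, with coordinates $(r,w)$, to $L_0$ along $r=3$. The result $Y$ is equivariantly diffeomorphic to $L\setminus\{p\}$. Sets such as $\{r\geq1\}$ are understood to include $L_0$. Let
\[
M^\circ=(Y\times\R)\big/\big((x,\theta)\sim(\sigma x,\theta+2\pi)\big),
\]
and fix an orientation of $M^\circ$.

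A \emph{framing} is a smooth map $\lambda:\R\to SO(3)$ with $\lambda(0)=1$ and $\lambda(\theta+2\pi)=O_e(\pi)\lambda(\theta)$. Let $D$ be the open unit disc, with polar coordinates $(r,\theta)$. Glue $D\times S^2$ to $M^\circ$ by
\[
\big((r,\theta),w'\big)\longmapsto\big((r,\lambda(\theta)w'),\theta\big),\qquad0<r<1 .
\]
This gives a closed oriented manifold $M_\lambda$, the disjoint union of $M^\circ$ and the central sphere $\{0\}\times S^2$.

\begin{lem}\label{l4.1}
Every $M_\lambda$ is diffeomorphic to the standard $S^4$.
\end{lem}

\begin{proof}
The map $L\to L/\sigma=S^3$ is the double cover branched over a trefoil \cite{Rol}. By Zeeman's theorem \cite{Zee}, the exterior of the $2$-twist spun trefoil in $S^4$ is the mapping torus of $\sigma|_{L_0}$. The manifold $M_\lambda$ is obtained by gluing $D^2\times S^2$ to this exterior. By \cite{Glu} it is $S^4$ or the Gluck twist of $S^4$ along this knot. The Gluck twist along a twist spun knot is again $S^4$, by Gordon \cite{Gor}; see also \cite{Pao}.
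\end{proof}

The circle $\R/2\pi\Z$ acts on framings by
\begin{equation}\label{4.1}
(s\cdot\lambda)(\theta)=\lambda(\theta+2s)\lambda(2s)^{-1}.
\end{equation}
It also acts on $M^\circ$ by $(x,\theta)\mapsto(x,\theta-2s)$. This map extends to a diffeomorphism $T_s:M_\lambda\to M_{s\cdot\lambda}$, which on $D\times S^2$ is
\begin{equation}\label{4.2}
T_s\big((r,\theta),w'\big)=\big((r,\theta-2s),\lambda(2s)w'\big).
\end{equation}

\subsection{The metrics}

\begin{prop}\label{p4.2}
There are $\delta_0>0$ and metrics $g_{\lambda,\delta}$ on $M_\lambda$, depending continuously on $\lambda$ and $\delta\in(0,\delta_0]$, with the following properties.
\begin{enumerate}
\item The map $T_s$ is an isometry from $g_{\lambda,\delta}$ to $g_{s\cdot\lambda,\delta}$.
\item For each compact set $\Lambda$ of framings there is $\delta(\Lambda)>0$ such that $g_{\lambda,\delta}\in\cR_\varepsilon$ whenever $\lambda\in\Lambda$ and $\delta\leq\delta(\Lambda)$.
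\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. Two fixed functions.}
Choose a smooth function $h$ on $[0,3]$ with $h=\sin r$ on $[0,1]$, $h''<0$ on $(0,2)$, and $h$ constant on $[2,3]$. We also arrange that $h'=\exp(-1/(2-r))$ just below $r=2$, so that $h'/|h''|$ is bounded on $[\frac12,2)$.

Choose a smooth function $F_0$ with $F_0=0$ on $[0,\frac12]$, $F_0'>0$ on $(\frac12,3]$, and $F_0''<0$ on $[1,3]$. For a sufficiently small $c_0>0$, the function $F=1+c_0F_0$ satisfies
\begin{equation}\label{4.3}
-\frac{h''}{h}-2\frac{F''}{F}>0\ \text{ on }[\tfrac12,3],\qquad
-h''-2\frac{F'}{F}h'>0\ \text{ on }[\tfrac12,2).
\end{equation}

\textbf{Step 2. The region $r\geq\frac12$.}
Give the collar in $Y$ the metric $dr^2+\delta^2F^2g_{S^2}$. For small $\delta$ it has positive sectional curvature on $1\leq r\leq3$. Give $L_0$ the metric of Proposition \ref{p3.2} with $s_0=\delta F'(3)$, scaled to have boundary radius $\delta F(3)$. Then Lemma \ref{l2.1} applies at $r=3$. We obtain a $\sigma$-invariant metric $g_Y$ which is admissible on $\{r\geq1\}$ and is unchanged on $\{r\leq\frac52\}$.

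For a positive $\sigma$-invariant function $H$ on $Y$, the metric $g_Y+H^2d\theta^2$ descends to $M^\circ$. Its Ricci tensor is block diagonal, with blocks
\[
\Ric_{g_Y}-H^{-1}\nabla^2H\qquad\text{and}\qquad-H^{-1}\Delta H .
\]
First take $H=h$, extended as a constant over $L_0$. On $\frac12\leq r\leq2$ the eigenvalues of the first block are
\[
-\frac{h''}{h}-2\frac{F''}{F}\qquad\text{and}\qquad
\frac{1-\delta^2F'^2}{\delta^2F^2}-\frac{F''}{F}-\frac{F'h'}{Fh}.
\]
They are positive for small $\delta$. On $\{r\geq2\}$ the first block is $\Ric_{g_Y}>0$. By \eqref{4.3}, the second block is positive for $\frac12\leq r<2$, and it vanishes on $\{r\geq2\}$.

The inequality $\Rm>-\varepsilon R\,\mathrm{Id}$ holds on $\{r\geq2\}$, where the metric is locally the product of an admissible metric and a line. It holds on $\frac12\leq r\leq2$ for small $\delta$, because there $\delta^2F^2\Rm$ converges uniformly to the curvature operator of $S^2\times\R^2$. These requirements determine $\delta_0$.

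Now solve $\Delta\phi_0=-1$ on $\{r\geq1\}\subset Y$ with zero boundary values. The solution is $\sigma$-invariant. Let $\phi$ be the product of $\phi_0$ with a fixed cutoff function of $r$ which vanishes for $r\leq\frac54$ and equals $1$ for $r\geq\frac32$. Put $H=h+\nu\phi$. On $\{r\geq\frac32\}$ we have $-\Delta H\geq\nu$. All other inequalities above are strict on compact sets, so they persist for small $\nu>0$. Hence $g_Y+H^2d\theta^2$ satisfies both conditions defining $\cR_\varepsilon$ on $\{r\geq\frac12\}$. Nothing so far depends on $\lambda$.

\textbf{Step 3. The region $r\leq\frac12$.}
Let $\chi(r)$ vanish near $0$ and equal $1$ for $r\geq\frac14$. The function $\lambda^{-1}\lambda'$ is $2\pi$-periodic with values in $\mathfrak{so}(3)$. On $\{r\leq\frac12\}\subset D\times S^2$ set
\[
g_{\lambda,\delta}=dr^2+\sin^2r\,d\theta^2+\delta^2\big|dw'+\chi(r)\,\lambda^{-1}\lambda'(\theta)\,w'\,d\theta\big|^2 .
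\]
This is smooth at $r=0$. Where $\chi=1$, the last term is $\delta^2|dw|^2$ with $w=\lambda w'$, so the metric agrees with that of Step 2. Property (1) follows from \eqref{4.1} and \eqref{4.2}.

The metric is a connection metric over a disc of curvature $1$, with totally geodesic round fibers of radius $\delta$. The connection does not depend on $\delta$. By the formulas for the canonical variation \cite[9.70]{Bes}, the Ricci tensor in an orthonormal frame has horizontal block $I+O(\delta^2)$, vertical block $\delta^{-2}I+O(\delta^2)$, and mixed block $O(\delta)$. Also $\delta^2\Rm$ converges to the curvature operator of $S^2\times\R^2$. These estimates are uniform for $\lambda\in\Lambda$, which proves (2).

\textbf{Step 4. Continuity.}
After $\delta$ we chose, in order, $\tau$, $\eta$, two gluing widths, and $\nu$. Each of these only has to lie below a positive bound which is locally uniform in the preceding parameters. We may therefore choose all of them as continuous functions of $\delta$. The construction is then continuous in $(\lambda,\delta)$.
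\end{proof}

\section{Proof of Theorem \ref{t1.2}}\label{s5}

For odd $n\geq3$, the framing $\lambda_n(\theta)=O_e(n\theta/2)$ is fixed by \eqref{4.1}. So the maps $T_s$ define a circle action $\alpha_n$ on $M_{\lambda_n}$. We identify this manifold with $S^4$, preserving orientation.

By \eqref{4.2}, the action rotates $D$ at speed $2$ and the central sphere at speed $n$. It has exactly two fixed points, the poles of the central sphere, and the weights at each are $2$ and $n$ up to sign. The other points of the central sphere have isotropy $\Z_n$. A point $(x,\theta)\in M^\circ$ has isotropy $\Z_2$ if $\sigma x=x$, and trivial isotropy otherwise. Thus, if $\Omega$ is the union of the free orbits,
\[
\Omega/S^1=(L\setminus\operatorname{Fix}\sigma)/\sigma
\]
is the complement of a trefoil.

\begin{lem}\label{l5.1}
No orientation-preserving diffeomorphism of $S^4$ conjugates $\alpha_n$ to its inverse. No compact connected Lie subgroup of $\Diff(S^4)$ contains $\alpha_n$ properly.
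\end{lem}

\begin{proof}
Such a diffeomorphism would induce an orientation-reversing diffeomorphism of $\Omega/S^1$. There is none, since the trefoil is chiral \cite{Dehn} and knots are determined by their oriented complements \cite{GL}.

Let $G$ be a compact connected group containing $\alpha_n$ properly. If $G$ has rank one, then $\alpha_n$ is a maximal torus and some element of $G$ inverts it. This element preserves orientation, which we have just excluded.

Otherwise $\alpha_n$ lies in a two-torus acting effectively. By Orlik and Raymond \cite{OR}, the orbit space of this torus is a disc, and the interior of the disc corresponds to the free orbits. These orbits form a copy of $T^2\times\R^2$ in $\Omega$ whose complement has codimension two. Then $\pi_1(\Omega)$ is abelian. This is impossible, because $\pi_1(\Omega)$ surjects onto the trefoil group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}]
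By Proposition \ref{p4.2}, $\alpha_n$ preserves $g_{\lambda_n,\delta}$, which lies in $\cR_\varepsilon$ for small $\delta$. The isotropy groups distinguish the actions. A linear circle action lies in a two-torus, so $\alpha_n$ is not linear by Lemma \ref{l5.1}. The fixed set of $\Z_n$ is the central sphere. Its complement $M^\circ$ has fundamental group $\Z_3\rtimes\Z$, so it is knotted.
\end{proof}

\section{Cohomology classes of the moduli space}\label{s6}

From now on either $\cD=\Diff_+(S^4)$ and $j\geq1$, or $\cD=\Diff(S^4)$ and $j\geq2$ is even. Homology and cohomology have rational coefficients. We associate with each $\alpha_n$ a class $\omega_n\in H^{2j+1}(\cM)$.

\subsection{Symmetric metrics}

Let $\cS_n\subset\Met$ be the set of metrics invariant under some $\cD$-conjugate of $\alpha_n$. It is closed by the slice theorem. By Lemma \ref{l5.1}, for $g\in\cS_n$ this circle is the identity component of $\Isom(g)$. In particular the sets $\cS_n$ are pairwise disjoint.

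For any metric $g$, the quadratic form $\int|\mathcal L_\xi g|^2$ on vector fields $\xi$ defines a nonnegative self-adjoint elliptic operator $\mathcal K_g$. Its kernel consists of the Killing fields.

\begin{lem}\label{l6.1}
The set $\cS_n$ has a $\cD$-invariant open neighborhood $\cU_n$ with the following properties.
\begin{enumerate}
\item Every metric in $\cU_n\setminus\cS_n$ has finite stabilizer.
\item For $g\in\cU_n$ the lowest eigenvalue of $\mathcal K_g$ is simple. An eigenfield $\xi_g$ has exactly two zeros, and its linearization at each zero has no real eigenvalue.
\item If $\cD=\Diff_+(S^4)$, then $\xi_g$ can be chosen continuously and equivariantly on $\cU_n$.
\end{enumerate}
\end{lem}

\begin{proof}
Property (2) holds on $\cS_n$, where $\xi_g$ is the Killing field, and it is an open invariant condition. Let $g\in\cS_n$ and let $g'$ lie in a slice at $g$. The group $\Isom(g')\subset\Isom(g)$ is finite or contains the circle, and in the second case $g'\in\cS_n$. This gives an invariant open set satisfying (1) and (2).

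Suppose $\cD=\Diff_+(S^4)$, and normalize $\xi_g$ in $L^2$, so that only a sign has to be chosen. A metric $g\in\cS_n$ is invariant under $\varphi\alpha_n\varphi^{-1}$ for some $\varphi\in\cD$. By Lemma \ref{l5.1}, the generator of this action does not depend on the choice of $\varphi$. This selects a sign at $g$ which is preserved by $\Isom(g)$. The choice extends by continuity to a small slice, and then equivariantly to a neighborhood of the orbit. The extension agrees with the selected sign at all points of $\cS_n$ in the slice, since they have the same circle of isometries.

So the sheaf of continuous equivariant choices of sign has a section over the closed set $\cS_n/\cD$. Since $\cM$ is metrizable, the section extends to a neighborhood. Shrinking $\cU_n$ gives (3).
\end{proof}

\subsection{The classes $\omega_n$}

The pairs $(g,x)$ with $g\in\cU_n$ and $\xi_g(x)=0$ form an equivariant double cover of $\cU_n$. It carries the equivariant vector bundle $V$ with fibers $T_xS^4$. If $\cD=\Diff_+(S^4)$, it also carries the subbundle $V^+\subset V\otimes\mathbb C$ on which the linearization of $\xi_g$ has eigenvalues with positive imaginary part. Define
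\[
\beta_n\in H^{2j}\big((\cU_n)_{\cD}\big)
\]
to be the transfer from the double cover of $c_1(V^+)^j$ if $\cD=\Diff_+(S^4)$, and of $p_1(V)^{j/2}$ if $\cD=\Diff(S^4)$.

An $\alpha_n$-invariant metric gives a map $BS^1\to(\cU_n)_{\cD}$. Let $u$ generate $H^2(BS^1;\Z)$. At both zeros the weights of $V^+$ are $2$ and $n$, with one common sign. So in the two cases the pullback of $\beta_n$ is
\begin{equation}\label{6.1}
\pm2(2+n)^ju^j\qquad\text{or}\qquad2(4+n^2)^{j/2}u^j ,
\end{equation}
and it is nonzero.

Put $U_n=\cU_n/\cD$ and $S_n=\cS_n/\cD$. By \eqref{2.1}, the restriction of $\beta_n$ descends to a class $\bar\beta_n\in H^{2j}(U_n\setminus S_n)$. We define
\[
\omega_n\in H^{2j+1}(\cM)
\]
as the Mayer--Vietoris coboundary of $\bar\beta_n$ for the open cover $\{U_n,\ \cM\setminus S_n\}$.

\subsection{Evaluation}

Let $N$ be a closed oriented manifold of dimension $2j+2$ with a circle action whose fixed set $N^{S^1}$ is finite. Away from this finite set, $Q=N/S^1$ is an oriented rational homology manifold. It therefore has a fundamental class $[Q]\in H_{2j+1}(Q)$.

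Let $E\to N$ be an oriented smooth $S^4$-bundle with a fiberwise metric. Suppose that the circle action lifts to $E$ and maps fibers isometrically to fibers. Taking the isometry class of the fiber defines a continuous map $\Phi:Q\to\cM$.

\begin{prop}\label{p6.2}
Suppose that for each $v\in N^{S^1}$ the action on the oriented fiber $E_v$ is equivalent to some $\alpha_{m(v)}$. Then $\langle\omega_n,\Phi_*[Q]\rangle$ is a sum of nonzero rational numbers, one for each $v$ with $m(v)=n$.
\end{prop}

\begin{proof}
The preimage of $S_n$ in $N$ is compact and invariant. Choose a compact invariant domain $W\subset N$ with smooth boundary which contains this preimage in its interior and is mapped into $U_n$. The fiber over a fixed point has infinite isometry group. Hence, by Lemma \ref{l6.1}(1), the fixed points in $W$ are exactly those with $m(v)=n$, and none lies on $\partial W$. By the definition of $\omega_n$,
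\[
\langle\omega_n,\Phi_*[Q]\rangle=\pm\langle\Phi^*\bar\beta_n,[\partial W/S^1]\rangle .
\]

The Borel construction of $E|_W$ is a bundle of Riemannian four-spheres over $ES^1\times_{S^1}W$. Its classifying map takes values in $(\cU_n)_{\cD}$ and covers $\Phi$. Let $\beta\in H^{2j}_{S^1}(W)$ be the pullback of $\beta_n$.

Remove from $W$ a small invariant ball around each fixed point $v$. Call the boundary of this ball $\Sigma_v$, and call the remaining manifold $W'$. The action on $W'$ has no fixed points, so $\beta$ descends to $W'/S^1$. On $\partial W/S^1$ it restricts to $\Phi^*\bar\beta_n$. Since $W'/S^1$ is a rational homology between $\partial W/S^1$ and the spaces $\Sigma_v/S^1$,
\[
\langle\Phi^*\bar\beta_n,[\partial W/S^1]\rangle=\sum_{m(v)=n}\langle\beta,[\Sigma_v/S^1]\rangle .
\]
On the ball around $v$, the class $\beta$ is the nonzero multiple \eqref{6.1} of $u^j$. The space $\Sigma_v/S^1$ is a weighted projective space of complex dimension $j$, and $u^j$ generates its top rational cohomology. So each term is nonzero.
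\end{proof}

\section{Proof of Theorem \ref{t1.1}}\label{s7}

Let $n\equiv3\pmod4$ with $n\geq8(j+1)+3$, and let $N=(S^2)^{j+1}$. For $v=(v_1,\dots,v_{j+1})\in N$ and $0\leq i\leq j+1$, define the framings
\[
\mu_i^v(\theta)=\lambda_{n-4(j+1)}(\theta)\,O_{v_1}(2\theta)\cdots O_{v_i}(2\theta),\qquad \lambda^v=\mu^v_{j+1}.
\]

\begin{lem}\label{l7.1}
The formula $(s\cdot v)_i=\mu^v_{i-1}(2s)\,v_i$ defines a smooth circle action on $N$, and $\lambda^{s\cdot v}=s\cdot\lambda^v$. The fixed points are the points $(\pm e,\dots,\pm e)$. At a fixed point with $l$ minus signs, $\lambda^v=\lambda_{n-8l}$.
\end{lem}

\begin{proof}
For $A\in SO(3)$ we have $O_{Av}(\vartheta)=AO_v(\vartheta)A^{-1}$. Induction on $i$ then gives
\[
\mu_i^{s\cdot v}(\theta)=\mu_i^v(\theta+2s)\,\mu_i^v(2s)^{-1}.
\]
This identity implies the group law and the relation $\lambda^{s\cdot v}=s\cdot\lambda^v$. The action has period $2\pi$ because $\mu_i^v(4\pi)=1$.

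If $v_1,\dots,v_{i-1}\in\{\pm e\}$, then $\mu^v_{i-1}(2s)$ is the rotation about $e$ through an odd multiple of $s$. It fixes $v_i$ for all $s$ exactly when $v_i=\pm e$. This determines the fixed points, and the last assertion follows by adding the angles.
\end{proof}

Denote the quotient of $N$ by this action by $Q_n$.

\begin{lem}\label{l7.2}
A nonzero multiple of $[Q_n]$ is represented by a map $S^{2j+1}\to Q_n$.
\end{lem}

\begin{proof}
The space $Q_n$ is a finite complex. It is simply connected, being the quotient of a simply connected manifold by a compact connected group.

The cohomology of $N$ lies in even degrees, so $H^*_{S^1}(N)$ is a free $\Q[u]$-module. By the localization theorem \cite{AP}, it injects into $H^*_{S^1}(N^{S^1})$. The latter vanishes in odd degrees. The exact sequence of the pair therefore gives, for $i\geq1$,
\[
H^{2i}(Q_n)=H^{2i}(Q_n,N^{S^1})=H^{2i}_{S^1}(N,N^{S^1})=0 .
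\]

A simply connected finite complex whose reduced rational homology lies in odd degrees is rationally a wedge of spheres \cite{Bau}. Indeed, it has a rational model with cells of odd dimension only. By induction all attaching maps are rationally trivial, since a wedge of odd-dimensional spheres has no rational homotopy in even degrees. Hence the rational Hurewicz map of $Q_n$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.1}]
Write $k=2j+1$. The two parts of the theorem are the two choices of $\cD$ in Section \ref{s6}.

The loop $\theta\mapsto O_v(2\theta)$, $\theta\in[0,2\pi]$, is null-homotopic in $SO(3)$. As $n\equiv3\pmod 4$, every $\lambda^v$ can therefore be joined to $\lambda_3$ by a path of framings. Let $\Lambda$ consist of all $\lambda^v$, $v\in N$, together with one such path. Choose $\delta\leq\min\{\delta(\Lambda),\delta(\{\lambda_3\})\}$.

The manifolds $(M_{\lambda^v},g_{\lambda^v,\delta})$ form a bundle of oriented Riemannian four-spheres over $N$. By Lemma \ref{l7.1} and Proposition \ref{p4.2}, the maps $T_s$ lift the circle action isometrically, and we obtain a continuous map
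\[
\Phi_n:Q_n\longrightarrow\cR_\varepsilon/\cD .
\]
Its image lies in the path component that contains the metrics $g_{\lambda_3,\delta'}$ with $0<\delta'\leq\delta(\{\lambda_3\})$. This component is independent of $n$ and $j$, and we take the base point in it.

By Lemma \ref{l7.1}, the fixed points of $N$ carry the actions $\alpha_{n-8l}$ with $0\leq l\leq j+1$. The action $\alpha_n$ occurs exactly once, at $(e,\dots,e)$. Proposition \ref{p6.2} gives
\[
\langle\omega_n,(\Phi_n)_*[Q_n]\rangle\neq0,\qquad
\langle\omega_m,(\Phi_n)_*[Q_n]\rangle=0\quad\text{for }m>n .
\]
So the infinitely many classes $(\Phi_n)_*[Q_n]$ are linearly independent in $H_k(\cM)$. They are then also linearly independent in $H_k(\cR/\cD)$, because $\cR_\varepsilon\subset\cR\subset\Met$.

By Lemma \ref{l7.2}, nonzero multiples of these classes are the Hurewicz images of elements of $\pi_k(\cR/\cD)$. Hence this group has infinite rank as well.
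\end{proof}

\begin{rem}
The product of a three-manifold of positive Ricci curvature with a line has positive isotropic curvature. So, for small $\nu$, our metrics have positive isotropic curvature outside the surgery region $\{r\leq2\}\cong D^2\times S^2$. Inside it their curvature is close, after scaling, to that of $S^2\times\R^2$, which lies on the boundary of this condition. Theorem \ref{t1.1} therefore applies to every relaxation of the form ``isotropic curvature $>-\varepsilon R$'', but it says nothing about positive isotropic curvature itself. We also have not determined whether the component used above contains the round metric.
\end{rem}

\end{document}
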